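# Nonuniqueness of bounded solutions of the Boltzmann equation near vacuum

Claude

*Autonomous unpublished manuscript*

**Abstract.** For hard spheres, cutoff hard potentials and cutoff Maxwell molecules on $\mathbb R^3_x\times\mathbb R^3_v$, we construct a smooth initial datum with a continuum of global bounded solutions. The mass, energy and supremum norm can be arbitrarily small. Every solution satisfies the local conservation laws and the entropy identity.

## 1. Introduction

Write $D=\partial_t+v\cdot\nabla_x$. The Boltzmann equation is
$$Df=Q(f,f)=Q^+(f,f)-Q^-(f,f),\qquad Q^-(f,f)=\nu_ff,\tag{1}$$
where
$$Q^+(F,G)=\iint B\,F(v')G(v_*')\,d\sigma\,dv_*,\qquad \nu_F=\iint B\,F(v_*)\,d\sigma\,dv_*,$$
and $v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma$ with $\sigma\in\mathbb S^2$. We assume
$$B=|v-v_*|^\gamma\, b\Big(\tfrac{v-v_*}{|v-v_*|}\cdot\sigma\Big),\qquad 0\le\gamma\le1,\qquad b\in C([-1,1]),\quad b>0\text{ on }(-1,1).$$
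Hard spheres have $\gamma=1$ and constant $b$.

### Previous results

DiPerna and Lions [4] constructed global renormalized solutions. Uniqueness is known under stronger control of large velocities. Examples are Maxwellian bounds [9, 7], small data with sufficient polynomial decay [1], and a Gaussian-weighted class that admits unbounded data [15].

In the spatially homogeneous case, energy-conserving solutions are unique [11], and Wennberg's counterexamples [16] have increasing energy. The hard-sphere ill-posedness theorem of [2] compares different initial data.

The best known nonuniqueness results are due to OpenAI [13, 14]. They give two entropy solutions for hard spheres on the torus with the same datum, and in [14] both obey the local conservation laws. That datum has bounded velocity support and is **unbounded**: its amplitude diverges at shrinking spatial scales. This leaves open whether uniqueness holds for bounded or smooth data, or among bounded solutions. We show that it does not.

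### The result

Let $\Theta=1+|v|^2+|x-tv|^2$. A *mild solution* satisfies the time-integrated form of (1) along almost every free trajectory.

**Theorem.** *Let $0\le\kappa<(1+3\gamma)/2$ and $\eta>0$. There is a nonnegative $f_0\in C^\infty(\mathbb R^6)$, supported in $\{|x|\le\eta\}$ and with $\int(1+|v|^2)f_0\le\eta$, for which (1) has a continuum of distinct global mild solutions. Each has the following properties.*

1. *$0\le f\le\eta\langle v\rangle^{-\kappa}$ for all $t\ge0$, and $f\in C([0,\infty);L^p(\mathbb R^6))$ for $1\le p<\infty$.*
2. *$\int_0^\infty\!\int\Theta\,Q^\pm(f,f)\,dx\,dv\,dt<\infty$. In particular, $f$ is a distributional and a renormalized solution.*
3. *Mass, momentum and energy are conserved locally and globally. The entropy is finite, and for all $t$*
$$\int f\log f\,(t)+\frac14\int_0^t\!\!\int B\,(f'f_*'-ff_*)\log\frac{f'f'_*}{ff_*}=\int f_0\log f_0 .$$
4. *$\int\langle v\rangle^\gamma f\,dv\le C/t$.*

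The main advance over [13, 14] is that the datum is smooth and bounded and the solutions stay bounded. The range $0\le\gamma<1$, the continuum of solutions and the equality in the entropy law are also new. Our setting is the whole space, and our datum has a polynomial velocity tail. We do not claim that the solutions are smooth.

For Maxwell molecules, property 4 reaches the endpoint of a uniqueness criterion. With $\rho_f=\int f\,dv$, two solutions satisfy
$$\tfrac d{dt}\|f-\tilde f\|_1\le C\|\rho_f+\rho_{\tilde f}\|_\infty\|f-\tilde f\|_1.$$
So uniqueness holds in the class $\rho\in L^1_tL^\infty_x$. The theorem shows that it fails in $L^{1,\infty}_tL^\infty_x$.

### Method and credit

Nguyen, Yang and Yang [12] construct small self-similar solutions by comparing two growth rates. The mass of a nonnegative difference obeys $M'\le C\varepsilon M/t$, while scaling forces it to grow faster, so it vanishes.

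We use this comparison in both directions. For a large, asymptotically self-similar background, collisions multiply a nonnegative perturbation faster than scaling requires. The perturbation that the background creates by itself vanishes to such high order that the mass balance keeps it negligible. Lemma 1 and Lemma 2(b) adapt the critical gain estimate and the collision-tree argument of [12].

Finely interlaced cold streams, the hot–cold decomposition and the branching growth of a vanishing seed appear in [13, 14]. Deriving nonuniqueness from self-similar instability is the programme of Jia and Šverák [8]. Two standard tools also appear: a small gain constant for large polynomial weights (compare [6]), and an $L^1$–$L^\infty$ Duhamel argument (compare [3]).

Our construction places the cascade at infinite velocity. Equation (1) is invariant under
$$f\mapsto T^{-1}V^{-3-\gamma}f\big(t/T,\;x/(TV),\;v/V\big).\tag{2}$$
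For $T=V^{-s}$, this multiplies the supremum by $V^{s-3-\gamma}$ and the energy by $V^{5-\gamma-2s}$. Fix $s$ with
$$\tfrac{5-\gamma}2<s<3+\gamma-\kappa .\tag{3}$$
Then $s>2$, and both factors tend to zero as $V\to\infty$. The central estimate is Lemma 7, which bounds the whole perturbation at all times by a single observable.

## 2. Preliminaries

We may assume that $b$ is even and $\int b\,d\sigma=1$. Then $Q^+$ is symmetric and
$$\int 2Q^+(F,G)\,\phi\,dv=\int G\,\mathcal A_F\phi\,dv,\qquad \mathcal A_F\phi(v):=\iint B\,\big(\phi(v')+\phi(v'_*)\big)\,d\sigma\,F(dv_*).$$
The Carleman representation (see [12, Lemma 3.2]) gives, for $F,G\ge0$,
$$Q^+(F,G)(v)\le4\|b\|_\infty\int_{\mathbb R^3}\frac{F(v-a)}{|a|}\int_{a^\perp}r^{\gamma-1}G(v-z)\,dz\,da,\qquad r^2=|a|^2+|z|^2.\tag{4}$$
Here $v'=v-a$, $v'_*=v-z$ and $r=|v-v_*|$.

A *line* is a free trajectory $t\mapsto(t,y+tv,v)$. The function $\Theta$ is constant on lines and is a collision invariant. Set
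$$q=5+512\pi\|b\|_\infty,\qquad \Phi=\Theta^{-q},\qquad P=4q(2q+3).$$
At fixed $(t,x)$,
$$\Theta=\Theta_0+(1+t^2)|v-v_0|^2,\qquad \Theta_0=1+\frac{|x|^2}{1+t^2},\qquad v_0=\frac{tx}{1+t^2}.$$
Consequently
$$\int\Theta^{1/2}\Phi\,dv\le C(1+t)^{-3},\qquad \nu_\Phi\le C(1+t)^{-3}\min\{\langle v\rangle,\ t^{-\gamma}\langle x-tv\rangle\}.\tag{5}$$

**Lemma 1.** *Along every line, $\int_0^\infty\nu_\Phi\,dt\le C$ and $\int_0^\infty Q^+(\Phi,\Phi)\,dt\le C\Phi$.*

*Proof.* Let $y_\perp$ be the projection of $y$ onto $a^\perp$. Then
$$\int_0^\infty\Phi(t,y+tv,v-a)\,dt\le C|a|^{-1}\langle v-a\rangle^{-4}\langle y_\perp\rangle^{-4}.$$
Multiplying by $|a|^\gamma$ and integrating in $a$ gives the first bound.

The sum $\Theta'+\Theta'_*=\Theta+\Theta_*$ is at least $\max(\Theta,r^2/2)$. Hence $\Phi'\Phi_*'\le C(\Theta+r^2)^{-q}(\Phi'+\Phi'_*)$, and by symmetry it suffices to treat $\Phi'$. In Carleman variables the plane integral is
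$$2\pi\int_{|a|}^\infty r^\gamma(\Theta+r^2)^{-q}\,dr\le C\Theta^{1-q}.$$
It remains to bound $\int|a|^{-2}\langle v-a\rangle^{-4}\langle y_\perp\rangle^{-4}\,da$ by $C/\Theta$. Dropping the last factor gives $C\langle v\rangle^{-2}$. In polar coordinates, the radial integral is bounded and the angular integral is at most $C\langle y\rangle^{-2}$. Taking the smaller bound completes the proof. ∎

## 3. The datum and the cold gas

### Cells

For $n\in\mathbb Z$ let $V_n=4^n$, $T_n=V_n^{-s}$ and $L_n=T_nV_n$. The *coordinates $(\tau,\xi,w)$ of cell $n$* are defined by
$$\tau=\frac t{T_n+t},\qquad x=22(L_n-tV_n)e_3+(L_n+tV_n)\xi,\qquad v=V_n\big(-22e_3+\xi+(1-\tau)w\big).$$
This is the classical lens transformation. Since $x-tv=L_n(22e_3+\xi-\tau w)$, it maps lines to lines, and $dx\,dv=(L_nV_n)^3d\xi\,dw$. If $f=T_n^{-1}V_n^{-3-\gamma}F$, then (1) becomes
$$(\partial_\tau+w\cdot\nabla_\xi)F=(1-\tau)^{1+\gamma}Q(F,F),\qquad 0\le\tau<1,$$
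and $\nu_f\,dt=(1-\tau)^{1+\gamma}\nu_F\,d\tau$.

*Cell $n$* is the space-time region $\{|\xi|\le10\}$. It lies in the slab
$$\{|\xi_3|\le11\}=\{11L_n-33tV_n\le x_3\le33L_n-11tV_n\}.$$
For every $t\ge0$, slab $n+1$ lies strictly below slab $n$. The slabs are locally finite in $\{t>0\}$.

Let $\Omega_n=\{|\xi|\le10,\ |w|\le2\}$. On this set $10V_n\le|v|\le34V_n$ and $|x-tv|\le34L_n$. Its velocity sections are balls of radius at most $2L_n/t$.

### Parameters and datum

Fix the numerical constants
$$w_0=10242,\quad \tau_0=\frac1{16w_0},\quad d_0=\frac{\tau_0}{640},\quad \varsigma=\frac{\tau_0}{d_0^2},\quad r_0=\frac1{80\varsigma}.$$
The remaining parameters are chosen in this order.

1. The exponent $p_0$ in (14), which depends only on $\gamma,b,s$, and $N=\max(16P,p_0+1)$.
2. A large amplitude $K$, in Proposition 4.
3. Numbers $W$ and $c_0$ depending on $K$, in Lemma 7.
4. A small period $\varepsilon\le1$ and integers $j,n_1$, in Proposition 4.
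5. An integer $M\ge N+3$, large in terms of $K$, in Lemma 7.
6. A small number $\delta>0$.

Unless stated otherwise, constants may depend on items 1–5. They never depend on $\delta$, on the cell index, or on the approximation parameters $J,\alpha,\theta$ introduced later.

Choose smooth functions $R_0,R_1,\chi$ with values in $[0,1]$ as follows:

- $R_0$ is supported in $\{|\xi|<8\}$ and equals $1$ on $\{|\xi|\le7\}$.
- $R_1$ is supported in $\{|\xi|<1,\ |\xi_3|<2d_0\}$ and equals $1$ on $\{|\xi|\le\frac12,\ |\xi_3|\le d_0\}$.
- $\chi$ is supported in the unit ball and equals $1$ on the ball of radius $\frac12$.

Let $\beta_\pm:\mathbb R\to[0,3]$ be smooth and $1$-periodic, with mean $1$ and disjoint supports. Put $R=R_0+KR_1$ and $\delta_n=\delta/(n+1)$.

The datum is $f_0=\sum_{n\ge0,\pm}T_n^{-1}V_n^{-3-\gamma}F^\pm_{n,0}$, where, in the coordinates of cell $n$,
$$F^\pm_{n,0}=R(\xi)\,\beta_\pm(\xi_3/\varepsilon)\,\delta_n^{-3}\pi^{-3/2}e^{-|\zeta|^2}\chi(\delta_n^{1/4}\zeta),\qquad\zeta=\frac{w\mp e_1}{\delta_n}.$$
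The sum is locally finite in $v$, so $f_0\in C^\infty$.

### The cold equation

Set
$$\omega(t)=\min(t,1),\qquad\vartheta(t)=\delta\,\omega(t),\qquad\|k\|_t=\sup_{(0,t]\times\mathbb R^6}\frac{|k|}{\vartheta^P\Phi},\qquad\|k\|=\sup_t\|k\|_t.$$
A Borel function $k$ is *admissible* if $0\le k\le\vartheta^P\Phi$. For admissible $k$, let $g_n^\pm=T_n^{-1}V_n^{-3-\gamma}F_n^\pm$ solve
$$Dg_n^\pm=\mathbf 1_{\{|w\mp e_1|\le\delta_n^{1/2}\}}Q^+(g_n^\pm,g_n^\pm)-(\nu_{g_n^\pm}+\nu_k)g_n^\pm,\qquad F_n^\pm(0)=F^\pm_{n,0}.$$
Define the *cold gas* and its *leakage* by
$$g[k]=\sum_{n,\pm}g_n^\pm,\qquad S[k]=\sum_{n,\pm}\mathbf 1_{\{|w\mp e_1|>\delta_n^{1/2}\}}Q^+(g_n^\pm,g_n^\pm).$$

**Lemma 2.** *For small $\delta$, the $g_n^\pm$ exist globally and are nonnegative. They have the following properties.*

*(a) Their supports in $(t,x)$ are pairwise disjoint, and $|w\mp e_1|\le\delta_n^{1/2}$ on the support of $g_n^\pm$. Moreover*
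$$\Big|\int F_n^\pm\,dw-R(\xi\mp\tau e_1)\beta_\pm(\xi_3/\varepsilon)\Big|\le\varepsilon,$$
$$g[k]\le G:=C\sum_{n\ge0}\delta_n^{-3}T_n^{-1}V_n^{-3-\gamma}\mathbf 1_{\Omega_n}\le C\delta^{-3}\langle v\rangle^{-\kappa}.$$

*(b) $0\le S[k]\le\vartheta^M(1+t)^{-2}\Phi$.*

*(c) For admissible $k,k'$,*
$$|g[k]-g[k']|\le C\vartheta^P\|k-k'\|_t\,G,\qquad|S[k]-S[k']|\le\delta\,\vartheta^P(1+t)^{-2}\|k-k'\|_t\,\Phi.$$

*Proof.* Write $F_n^\pm=\delta_n^{-3}\mathcal F(\tau,\xi\mp\tau e_1,\zeta)$. In the equation for $\mathcal F$, the transport velocity is $\delta_n\zeta$, the cutoff is $|\zeta|\le\delta_n^{-1/2}$, and the kinetic factor is $(1-\tau)^{1+\gamma}\delta_n^\gamma|\zeta-\zeta_*|^\gamma$.

This factor is at most $1$ for velocities within the cutoff. By conservation of energy, the gain and loss are therefore bounded bilinear maps for the norm $\sup e^{|\zeta|^2/2}|\mathcal F|$, uniformly in $\delta_n$. The usual iteration gives a nonnegative local solution.

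The spatial support of $\mathcal F$ spreads by at most $\delta_n^{1/2}$. For small $\delta$ the two streams thus remain disjoint and lie in $\Omega_n$. By (5),
$$\int_0^t\sup_{\Omega_n}\nu_{|k-k'|}\,dt'\le C\vartheta(t)^P\|k-k'\|_t.\tag{6}$$

The time-independent function $\mathcal F(0)$ solves the equation with $k=0$ up to an error of norm $O(\delta_n)$. Indeed, the transport term has this size. The collision term vanishes for a Maxwellian, and the factor $\chi$ affects only collisions with $|\zeta|^2+|\zeta_*|^2\ge\delta_n^{-1/2}/4$.

Gronwall's inequality and (6) now show that $\mathcal F$ exists for $0\le\tau<1$ and stays within $C\delta$ of $\mathcal F(0)$. Together with (3), this proves (a). They also show that the solutions for $k$ and $k'$ differ in norm by at most $C\vartheta^P\|k-k'\|_t$. This is the first part of (c).

For (b), let $a_i(\tau)$ be the norm of $\mathcal F$ restricted to $\{|\zeta|^2>2^i\delta_n^{-1/2}\}$. The datum vanishes on these sets. A collision with output in the $(i+1)$-st set has an input in the $i$-th. Hence $a_{i+1}(\tau)\le C\int_0^\tau a_i$, and $a_M\le C\tau^M$.

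Leakage occurs where $\delta_n^{-1}<|\zeta|^2\le2\delta_n^{-1}$. For small $\delta$ this region lies in the $(M+1)$-st set. So in cell $n$,
$$S[k]\le C\delta_n^{-3}T_n^{-2}(1-\tau)^2\,\tau^M e^{-1/(2\delta_n)}\mathbf 1_{\Omega_n}.$$
We have $1-\tau\le(1+t)^{-1}$ and $\tau\le\omega/T_n$, and $\Phi\ge cT_n^q$ on $\Omega_n$. Also
$$\sup_{n\ge0}\delta_n^{-3}T_n^{-M-q-2}e^{-(n+1)/(2\delta)}=o(\delta^M).$$
This proves (b). The same calculation, with $\vartheta^P\|k-k'\|_t$ in place of $\tau^M$, completes (c). ∎

Because the supports are disjoint, $g=g[k]$ satisfies
$$Dg=Q(g,g)-S[k]-\nu_kg.\tag{7}$$

**Lemma 3.** *Let $0\le g\le G$ and let $h$ be admissible. With $\mu(t)=C\vartheta^{-2q-2}(1+t)^{-2}$,*
$$2Q^+(g,\Phi)\le\big(\tfrac14\nu_g+\mu\,\Theta^{-1}\big)\Phi,\tag{8}$$
$$2Q^+(g,h)\le C\vartheta^{P/2-3}(1+t)^{-3/2}\rho_h^{1/2}.\tag{9}$$
*Along every line, $\int_0^\infty\omega\,\nu_G\,dt\le C\delta^{-3}$.*

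*Proof.* Fix $(t,x)$ in cell $n$, and let $\Theta_1$ be the maximum of $\Theta$ on the velocity section of $\Omega_n$. A velocity $u$ in that section satisfies $|x-tu|\le34$ and $|u|\le34V_n$. Therefore $\Theta_1\le C\min(\Theta_0\omega^{-2},V_n^2)$.

Put $\ell^2=\Theta_0/(1+t^2)$ and take $v_0$ as the origin of velocities. By (4),
$$2Q^+(g,\Phi)(v)\le8\|b\|_\infty\int\frac{g(u)}{|v-u|}\,I\,du,\qquad I=\int_{(v-u)^\perp}r^{\gamma-1}\Phi(v-z)\,dz.$$

*Suppose $\Theta(v)\ge4q\Theta_1$.* With $\lambda^2=\ell^2+|v|^2$, we have $\ell^2+|u|^2\le\lambda^2/(4q)$, so $|v-u|\ge\lambda/2$. On the plane of integration $v\cdot z=u\cdot z$, and hence
$$\ell^2+|v-z|^2\ge\lambda^2\big(1-\tfrac1{2q}\big)+\tfrac12|z|^2.$$
It follows that $I\le\frac{16\pi}{q-1}|v-u|^{1+\gamma}\Phi(v)$. The choice of $q$ gives the bound $\frac14\nu_g\Phi$.

*Suppose $\Theta(v)<4q\Theta_1$.* Splitting the integral at $|z|=\ell$ gives
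$$I\le C\ell^{1+\gamma}\Theta_0^{-q}\le CV_n^{1+\gamma}\omega^{-2q}\Phi(v).$$
Also
$$\int\frac{g(u)}{|v-u|}\,du\le C\delta_n^{-3}T_n^{-1}V_n^{-3-\gamma}(L_n/t)^2.$$
The product is $C\delta_n^{-3}T_n\,t^{-2}\omega^{-2q}\Phi$. Since $(n+1)^3T_n\le CV_n^{-2}\le C/\Theta$, this proves (8).

For (9), put $g$ in the plane integral of (4). That integral is at most $C\delta^{-3}t^{-1-\gamma}$. By (5), the remaining integral satisfies
$$\int\frac{h(v-a)}{|a|}\,da\le C\|h\|_{L^\infty_v}^{1/3}\rho_h^{2/3}\le C\vartheta^{P/2}(1+t)^{-1/2}\rho_h^{1/2}.$$

Finally, $\omega(1-\tau)\le T_n$, so $\omega\nu_G\,dt\le C\delta_n^{-3}T_n\langle w\rangle\,d\tau$ in cell $n$. A line spends $\tau$-time at most $C/\langle w\rangle$ in the cell. Summing over $n$ gives the last claim. ∎

All our solutions will be bounded by $\bar f=G+\vartheta^P\Phi$. The set $\Omega_n$ lies in $\{|\xi-\tau w|\le12,\ |w|\le2\}$, which is a union of lines. Enlarging $\Omega_n$ in this way gives a function $f^\sharp\ge\bar f$ that is constant on lines and satisfies
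$$\int\Theta f^\sharp\,dx\,dv\le C+C\sum_n\delta_n^{-3}V_n^{5-\gamma-2s}<\infty.$$
Within cell $n$, the integral of $\nu_G$ along a line is at most $C\delta_n^{-3}$. Using this for $G\nu_G$, and Lemmas 1 and 3 for the other terms, we get
$$\int_0^\infty\!\!\int\Theta\,Q^+(\bar f,\bar f)=\int_0^\infty\!\!\int\Theta\,\nu_{\bar f}\bar f<\infty.\tag{10}$$

## 4. Amplification

Let $t_n=T_n\tau_0/(1-\tau_0)$ be the time at which $\tau=\tau_0$ in cell $n$. At that time define
$$\Sigma_n=\{|\xi|\le r_0,\ |w-e_3|\le\tfrac1{10}\},\qquad m_n=\int_{\Sigma_n}h(t_n)\,dx\,dv.$$
The cold gas vanishes on $\Sigma_n$. For $0<c_0<1$ and $W>3$, put
$$Z_n=\{c_0T_n\le t\le KT_n,\ |\xi|\le5,\ 3\le|w|\le W\}.$$

**Proposition 4.** *Let $K$ be sufficiently large. For any $c_0,W$ there are $\varepsilon,j,n_1,C$ such that the following holds for all small $\delta$. Suppose that $h$ is admissible, vanishes for $t<t_J$, and satisfies*
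$$Dh+\nu_{g+h}h\ge2Q^+(g,h)\quad\text{for }t\ge t_J,\qquad g=g[h].$$
*Then*
$$m_{n-1}\ge4^{sN}m_n\quad(n>n_1),\qquad\int_{Z_n}\nu_g\,h\,dt\,dx\,dv\le Cm_{n-j}\quad(n\ge n_1+j).$$

The rest of this section proves the proposition.

### The dual series

Fix a final time $t^*$ and a function $\phi(x,v)\ge0$. With all integrals taken along the line through $(t,x,v)$, define
$$U_0=e^{-\int_t^{t^*}\nu_{g+h}}\,\phi\big(x+(t^*-t)v,v\big),\qquad U_{i+1}=\int_t^{t^*}e^{-\int_t^{t'}\nu_{g+h}}\,\mathcal A_gU_i\,dt'.$$
For $t_J\le t\le t^*$ and every $I$, iterating Duhamel's formula gives
$$\int\phi\,h(t^*)\ge\sum_{i\le I}\int U_i(t)h(t)+\int_t^{t^*}\!\!\int h\,\mathcal A_gU_I.\tag{11}$$

The sum $\sum_iU_i$ is the expected sum of $\phi$ over the descendants of one particle, when each collision with $g$ produces two descendants. Splitting the time integrals shows that these expectation operators compose over consecutive time intervals.

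Choose a continuous $\phi_n$ with $0\le\phi_n\le\mathbf 1_{\Sigma_n}$ and $\phi_n=1$ on $\{|\xi|\le r_0/2,\ |w-e_3|\le\frac1{20}\}$. We use the same function of $(\xi,w)$ for every $n$.

We first study the *averaged medium* $\bar g$. In every cell $n\in\mathbb Z$ it is given by
$$\bar F=\sum_\pm R(\xi\mp\tau e_1)\,\mathrm{Dirac}_{\pm e_1}(dw).$$
It is invariant under the scaling (2) that shifts the cell index. Let $\bar U_i$ be the terms of its dual series with $h=0$, and let $\bar U=\sum_i\bar U_i$. For continuous $\phi$, each $\bar U_i$ is continuous on $\{0<t\le t^*\}$.

**Lemma 5.** *A nonempty closed set $E\subset\mathbb R^3$ that contains, with each $w$, the two spheres with diameters $[w,\pm e_1]$ is all of $\mathbb R^3$.*

*Proof.* Let $u=\pm e_1$ and $w\in E$. One step can turn $w-u$ through any angle $\alpha\le\pi/2$, multiplying its length by $\cos\alpha$. Many small turns reach any direction with arbitrarily small loss of length. Thus $E$ contains the sphere of radius $|w-u|$ about $u$, and after one more step it contains the ball. That ball contains a point at distance $|w-u|+2$ from $-u$. Iterate. ∎

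We draw two consequences.

**Positivity.** *Let $t^*=t_{-j}>K$ and $\phi=\phi_{-j}$. Then $\bar U>0$ on the part $\{0<t\le K,\ |\xi|\le5\}$ of cell $0$, for every velocity.*

If $\bar U$ vanishes at a state with $t<t^*$, then all $\bar U_i$ and $\mathcal A_{\bar g}\bar U_i$ vanish on its forward line. At a point where both streams are present, Lemma 5 therefore shows that the zero set of $\bar U(t,x,\cdot)$ is empty or everything.

A zero in the stated region would thus propagate to the centre of cell $-j$ at any time $t'\in(K,t^*)$, and then to every velocity there. But $\bar U_0>0$ there for $w=e_3$ and $t'$ close to $t^*$.

**Steering.** *Fix a bounded set of initial velocities and a nonempty open set $O$. Start a particle at $\tau\le2\tau_0$ with $|\xi|\le\frac18$ and $|\xi_3|\le d_0/\sqrt2$. After $\tau$-time $1/K$, the expected number of its descendants within distance $C/K$ and with velocity in $O$ is at least $c$. The constants $c,C>0$ are independent of large $K$.*

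To see this, take a nonzero continuous $\varphi$ with $0\le\varphi\le\mathbf 1_O$. Let $\Pi$ be the operator $\mathcal A_F$ for $F=\mathrm{Dirac}_{e_1}+\mathrm{Dirac}_{-e_1}$. By Lemma 5, the continuous functions $\Pi^i\varphi$, $i\ge0$, have no common zero. By compactness, $\sum_{i\le i_0}\Pi^i\varphi\ge c$ on the given bounded set for some $i_0$.

Histories with at most $i_0$ collisions have bounded speeds, so they stay where both stream densities equal $K+1$. Their attenuation factors are at least $e^{-C}$. The $i$-th term of the series is therefore at least $e^{-C}\Pi^i\varphi/(2^ii!)$, which proves the claim.

**Lemma 6.** *Let $t^*=t_{-1}$ and $\phi=\phi_{-1}$. For large $K$, we have $\bar U(t_0)\ge ce^{K\tau_0/20}$ on $\Sigma_0$, with $c>0$ independent of $K$.*

*Proof.* All constants in this proof are independent of $K$.

*Growth in cell $0$.* For $\tau_0\le\tau\le2\tau_0$, set
$$X=2-16\varsigma\xi_3w_3-|w|^2,\qquad H=\exp\Big(-\tfrac K8(\tau-2\tau_0)-\tfrac K2\varsigma\xi_3^2\Big),$$
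$$\chi_1=\Big(\frac{d_0^2}4+\frac{\tau-\tau_0}{4\varsigma}-\xi_3^2\Big)_+,\qquad\chi_2=\Big(\frac1{16}+w_0(\tau-\tau_0)-|\xi|\Big)_+,\qquad\Psi=HX_+\chi_1\chi_2.$$
Where $\Psi>0$, we have
$$|\xi_3|\le d_0/\sqrt2,\qquad|\xi|\le\tfrac18,\qquad|w|\le w_0,\qquad\xi_3w_3<\tfrac1{8\varsigma}.\tag{12}$$
So $\chi_1$ and $\chi_2$ are nondecreasing along lines there.

Put $y=-\varsigma\xi_3w_3$. From $0<X\le2+16y$ we get $(\frac18-y)X\le\frac14$. Hence
$$(\partial_\tau+w\cdot\nabla_\xi)(HX)=H\big[K(y-\tfrac18)X-16\varsigma w_3^2\big]\ge-H\big[\tfrac K4+16\varsigma w_0^2\big].$$

The function $X$ is a collision invariant. A collision with either stream therefore satisfies
$$X(w')_++X(w'_*)_+-X(w)\ge X(\pm e_1)=1.$$
The total collision rate is at least $K/2$, because $|w-e_1|^\gamma+|w+e_1|^\gamma\ge1$. For $K\ge64\varsigma w_0^2$ we conclude that, almost everywhere along each line,
$$D\Psi-\nu_{\bar g}\Psi+\mathbf 1_{\{\Psi>0\}}\mathcal A_{\bar g}\Psi\ge0.$$

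Iterate the integral form of this inequality. The rates are bounded on $\{\Psi>0\}$, so the remainder tends to zero. Thus $\Psi(\tau_0)$ is at most the expected sum of $\Psi(2\tau_0)$ over descendants.

We have $\Psi(2\tau_0)\le C$, while $\Psi(\tau_0)\ge ce^{K\tau_0/10}$ on $\Sigma_0$. A particle in $\Sigma_0$ therefore has, in expectation, at least $ce^{K\tau_0/10}$ descendants satisfying (12) at $\tau=2\tau_0$.

*Passage to cell $-1$.* Join the position of such a descendant by a straight segment to the centre of cell $-1$ at the later time $t_{-1}$. Since the slabs are ordered and have flat faces in space-time, the segment meets no other cell.

In the coordinates of either cell, the segment has vertical displacement greater than $10$, horizontal displacement at most $\frac18$, and duration less than $1$. Hence $|w|+1<2w_3$ in both systems. The same holds for nearby segments.

The collision rate in $\tau$ is then at most $4w_3(1+K\mathbf 1_{|\xi_3|\le2d_0})$. Its total integral over both cells is at most
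$$160+32Kd_0=160+K\tau_0/20.$$

Steer the descendant into a small ball around the velocity of this segment. By compactness, finitely many balls, independent of $K$, suffice for all starting positions. Choose them so small that the subsequent flight reaches $|\xi|\le r_0/4$ in cell $-1$ at $\tau=\tau_0-1/K$. Then steer again into $|w-e_3|<\frac1{20}$.

The two steerings cost a constant factor, and the flight costs at most a factor $e^{160+K\tau_0/20}$. This proves the lemma. ∎

Fix $K$ so that $ce^{K\tau_0/20}>4^{sN}$, and fix $j$ with $t_{-j}>K$.

### Passage to the actual medium

Call a state with $t>0$ *regular* if there is no cell in whose coordinates both $w_3=0$ and $|\xi_3|\le10$. Regular states form an open set preserved by free flight.

Consider any sequence of media $g[h]$, with $h$ admissible, $\varepsilon\to0$, and $\delta\to0$ small enough for Lemma 2. Let also $n\to\infty$, and rescale cell $n$ to cell $0$. We claim that, for fixed $t^*$ and continuous $\phi$,
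$$U_i\to\bar U_i\quad\text{locally uniformly on regular states, for every }i.\tag{13}$$

Take a sequence of states converging to a regular state. Their forward segments meet only finitely many cells, and cross the layers of those cells transversally. By Lemma 2(a), the stream densities along these segments are bounded and converge weak-$*$ in time to the averaged densities. The normalized velocity distributions of the streams concentrate at $\pm e_1$. By Lemma 1, $\int\nu_h\,dt\le C\delta^P\to0$.

The attenuation factors therefore converge, which proves (13) for $i=0$. By induction, each $U_i$ is locally bounded, uniformly along the sequence.

Suppose (13) holds for $i$. In a collision of a regular state with $\pm e_1$, almost every $\sigma$ gives regular outputs. By dominated convergence, the angular integrals of $U_i$ converge boundedly at each time along the segment. Multiplying by the weak-$*$ convergent densities and integrating in time gives (13) for $i+1$.

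**Proof of Proposition 4.** Let $c_1=1/(16\pi\|b\|_\infty)$. The set $\Sigma_0$ at time $t_0$ and the set
$$\mathcal C=\{c_0\le t\le K,\ |\xi|\le5,\ |w|\le W+2,\ |w_3|\ge c_1\}$$
are compact sets of regular states.

By Lemma 6, positivity and compactness, there are $I$ and $c>0$ such that:

- $\sum_{i\le I}\bar U_i>4^{sN}$ on $\Sigma_0$, for the target $\phi_{-1}$;
- $\sum_{i\le I}\bar U_i>c$ on $\mathcal C$, for the target $\phi_{-j}$.

By (13), we can fix $\varepsilon$ and $n_1$ so that both inequalities hold for the actual medium rescaled from any cell $n>n_1$. This is uniform in small $\delta$ and admissible $h$.

The first inequality and (11) give $m_{n-1}\ge4^{sN}m_n$. For $n>J$ this is trivial, because $m_n=0$.

A collision in $Z_n$ has relative speed at least $1$ in cell coordinates. Each output has speed at most $W+2$, and satisfies $|w_3'|\ge c_1$ with probability at least $\frac12$. The second inequality thus gives $\sum_{i\le I}\mathcal A_gU_i\ge c\,\nu_g$ on $Z_n$. Applying (11) from time $t_J$ to each term yields
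$$c\int_{Z_n}\nu_gh\le(I+1)\,m_{n-j}.$$
If $t_{n-j}\le t_J$, the left side is zero. ∎

## 5. Estimates for the hot gas

Let $J>n_1$, $\alpha\in[0,1]$ and $\theta\ge0$. In this section $h$ is admissible, vanishes for $t<t_J$, and for $t\ge t_J$ solves
$$Dh+\nu_gh=2Q^+(g,h)+Q(h,h)+\alpha S[h],\qquad g=g[h],\qquad h(t_J)=\theta\mathbf 1_{\Sigma_J}.\tag{H}$$
The integrations below are justified by (10).

**Lemma 7.** *For all $t$,*
$$\|h(t)\|_{L^1}\le C\big(m_{n_1}\omega^N+\vartheta^M\big).$$
*If $\theta=0$, then $\|h(t)\|_{L^1}\le C\vartheta^M$.*

*Proof.* Let $\mathcal L=D+\mathcal A_g-\nu_g$ and $\psi_0=1+\omega^{2/s}|v|^2$.

*Step 1: the basic balance.* In cell $n$, put $\mathsf t=t/T_n$ and $\varrho=\sum_\pm\int F_n^\pm\,dw$. Lemma 2(a) gives $\varrho\le3K+4$ everywhere, and $\varrho\le4$ where $|\xi|>2$. With an absolute constant,
$$\nu_g\le C\varrho\,T_n^{-1}(1+\mathsf t)^{-3}(1+|v|/V_n).$$
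A collision with a cold particle of velocity $u$ increases the sum of $\psi_0$ over hot particles by exactly $\psi_0(u)$.

Let $t\le1$. Since $s>2$, we have
$$\psi_0(u)\le C(1+\mathsf t),\qquad|v|/V_n\le\mathsf t^{-1/s}\psi_0(v),\qquad D\psi_0\le\psi_0/t.$$
Therefore, again with an absolute constant,
$$\mathcal L\psi_0\le\Big(1+\frac{C\varrho}{1+\mathsf t}\Big)\frac{\psi_0}t.$$
Let $\mathcal E_n=\{t\le KT_n,\ |\xi|\le5-3\tau\}$. Outside these regions $\varrho/(1+\mathsf t)\le4$. So there is $p_0\ge2$, *independent of $K$*, such that
$$\mathcal L\psi_0\le p_0\,\psi_0/t\quad\text{outside }\textstyle\bigcup_n\mathcal E_n.\tag{14}$$

Everywhere, $\mathcal L\psi_0\le CK\psi_0/t$ for $t\le1$. For $t\ge1$, the bound on $\nu_g$ gives $\mathcal L\psi_0\le CKt^{-3}\psi_0$, because $L_n\le1$. Moreover
$$\int\psi_0\,Q(h,h)=0,\qquad\int\psi_0\,S[h]\le C\vartheta^M(1+t)^{-2}.$$

Choose $M$ larger than the coefficient $CK$ of $\psi_0/t$. Gronwall's inequality then proves the claim for $\theta=0$. It also reduces the general claim to $t\le1$.

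*Step 2: a corrected weight.* For $t\le1$ set
$$\psi=\psi_0+\sum_{n\ge0}e^{A(1-\tau)}\,\mathbf 1_{\mathcal E_n}\mathbf 1_{\{|w|\le3\}},$$
where each term uses the coordinates of its own cell. A line with $|w|\le3$ can leave $\mathcal E_n$ but cannot enter it. So all jumps of $\psi$ along lines are downward, and we may discard them in an upper bound.

In this step $C_K,c_K$ denote constants that depend on $K$ but on no later parameter. In $\mathcal E_n$,
$$(\mathcal A_g-\nu_g)\psi\le C_Ke^{A(1-\tau)}\nu_g,\qquad\nu_g\le C_K\langle w\rangle/T_n.$$
We treat three cases.

- If $|w|\le3$, then $De^{A(1-\tau)}\le-A(1+K)^{-2}T_n^{-1}e^{A(1-\tau)}$. Fix $A=A(K)$ so that this absorbs the collision term. For all other velocities, the collision term is then at most $C_K\mathsf t|w|/t$.
- If $|w|\ge W$ with $W$ large, then $|v|\ge c_KV_n|w|$. Thus $\psi_0\ge c_K\mathsf t^{2/s}|w|^2\ge c_K\mathsf t|w|^2$. Fix $W=W(K)$ so that the collision term is at most $\psi_0/t$.
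- If $3<|w|<W$ and $\mathsf t\le c_0$, the collision term is at most $1/t$ for a suitable $c_0=c_0(K)$.

The remaining states lie in $Z_n$. Together with (14), this gives
$$\mathcal L\psi\le\frac{p_0}t\,\psi+C\sum_n\nu_g\mathbf 1_{Z_n}.$$

*Step 3: conclusion.* The finitely many terms with $n<n_1+j$ are bounded by a constant. Since $\psi-\psi_0$ is nonnegative and bounded, (5) gives
$$\int\psi\,Q(h,h)\le C\int\nu_hh\le C\int\psi h.$$
Also $\psi\le C$ on $\Sigma_J$. Gronwall's inequality and Proposition 4 now yield
$$\int\psi h(t)\le C\Big[(t/t_J)^{p_0}m_J+\sum_{\substack{n\ge n_1+j\\ c_0T_n\le t}}(t/T_n)^{p_0}m_{n-j}+\vartheta^M\Big].$$
Proposition 4 also gives $m_n\le Cm_{n_1}T_n^N$ for $n\ge n_1$. Since $N>p_0$, the first two terms sum to at most $Cm_{n_1}t^N$. ∎

**Lemma 8.** *For small $\delta$, if $\|h(t)\|_{L^1}\le\vartheta^N$ for all $t$, then $\|h\|\le\frac12$.*

*Proof.* We have $|\Sigma_J|\ge cT_J^3$, and $\Phi\ge cT_J^q$ on $\Sigma_J$. The hypothesis at time $t_J$ therefore gives
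$$h(t_J)\le C\vartheta^{N-q-3}\Phi\le C\vartheta^{2P}\Phi.$$
Let $\mathcal Q(t,x)$ be the right side of (9). Lemmas 1 and 2(b) give
$$h\le h_1+C\vartheta^{2P}\Phi,\qquad h_1(t,x,v)=\int_{t_J}^t\mathcal Q\big(t',x-(t-t')v\big)\,dt'.\tag{15}$$

Since $\rho_h\le C$, the hypothesis implies $\|\mathcal Q(t)\|_{L^4_x}\le C(1+t)^{-3/2}\vartheta^{N/4}$. By Minkowski's inequality,
$$\|h_1(t,x,\cdot)\|_{L^4_v}\le\int_{t_J}^t(t-t')^{-3/4}\|\mathcal Q(t')\|_{L^4_x}\,dt'\le C\vartheta^{N/8}.$$
As $h\le\Phi$, (15) also gives $h\le(h_1\Phi)^{1/2}+C\vartheta^{2P}\Phi$. Hölder's inequality and $N\ge16P$ then yield $\rho_h\le C\vartheta^{2P}$.

Inserting this in (9) and (15) gives $h\le C\vartheta^{3P/2-3}$. In particular,
$$h\le C\delta\,\vartheta^P\Phi\quad\text{wherever }\Phi\ge\vartheta^{P/4}.$$

Now take a state with $\Phi<\vartheta(t)^{P/4}$. Let $t'\ge t_J$ be the first time on its line at which $\Phi\le\vartheta^{P/4}$. At that time $h\le C\delta\vartheta^P\Phi$, by the preceding bound or the bound at $t_J$.

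On $[t',t]$ we have $\Theta^{-1}\le\vartheta^{2q+3}$. So (8) gives
$$2Q^+(g,h)\le\vartheta^P\big(\tfrac14\nu_g+C\delta(1+t)^{-2}\big)\Phi$$
throughout this interval. Integrating (H) with the damping $\nu_g$ gives $h\le(\frac14+C\delta)\vartheta^P\Phi$. ∎

## 6. Proof of the theorem

### Step 1: a truncated equation

Fix $J>n_1$ and let $g^0=g[0]$. For a function $h$ on $\{t\ge t_J\}$, put $\hat h=\min(h_+,\vartheta^P\Phi)$, extended by zero to earlier times. Consider
$$Dh+\nu_{g^0}h=2Q^+(g^0,h)+\mathcal N(\hat h),\qquad h(t_J)=\theta\mathbf 1_{\Sigma_J},\tag{16}$$
where
$$\mathcal N(k)=2Q^+(g[k]-g^0,k)-\nu_{g[k]-g^0}\,k+Q(k,k)+\alpha S[k].$$
For admissible $h$, this is (H).

By Lemma 2(c), $|\mathcal N(k)-\mathcal N(k')|$ is at most $\|k-k'\|_t$ times
$$C\vartheta^{2P}\big(Q^+(G+\Phi,\Phi)+\nu_{G+\Phi}\Phi\big)+\delta\,\vartheta^P(1+t)^{-2}\Phi.$$
By Lemmas 1 and 3, the integral of this expression along a line up to time $t$ is at most $C\delta\,\vartheta(t)^P\Phi$.

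Use the norm $\sup_t\exp(-4\int_{t_J}^t\mu)\,\|h\|_t$. For fixed $J$ it is equivalent to $\|h\|$. By (8), the damped Duhamel integral of $2Q^+(g^0,\cdot)$ has operator norm at most $\frac14$.

The Duhamel map of (16) is therefore a contraction with constant $\frac14+C\delta$, uniformly in $J$. So (16) has a unique global solution with $\|h\|<\infty$, and it depends continuously on $(\alpha,\theta)$ in this norm.

Where $h<0$ we have $\hat h=0$, and the right side of (16) is at least $-2Q^+(g^0,h_-)$. Hence $(D+\nu_{g^0})h_-\le2Q^+(g^0,h_-)$. The same operator bound forces $h_-=0$. Thus $h$ is admissible and solves (H) whenever $\|h\|\le1$.

### Step 2: prescribing the observable

For $\alpha=\theta=0$ the solution is zero. Keep $\theta=0$ and increase $\alpha$ to $1$. Whenever $\|h\|\le1$, Lemmas 7 and 8 give $\|h\|\le\frac12$. By continuity, this bound holds at $\alpha=1$. There $m_{n_1}\le C\delta^M<\delta^{N+2}$.

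Now keep $\alpha=1$ and increase $\theta$. The initial condition forces $\|h\|\to\infty$, so there is a first $\theta^*$ with $\|h\|=1$. At $\theta^*$ we must have $m_{n_1}>\delta^{N+1}$, since otherwise Lemmas 7 and 8 would give $\|h\|\le\frac12$.

By the intermediate value theorem, for every
$$m\in[\delta^{N+2},\delta^{N+1}]$$
and every $J>n_1$, there is an admissible solution $h_J$ of (H) with $\alpha=1$ and $m_{n_1}=m$.

Adding (7) and (H) shows that $f_J=g[h_J]+h_J$ solves (1) for $t\ge t_J$. It satisfies
$$0\le f_J\le\bar f,\qquad\int_{\Sigma_{n_1}}f_J(t_{n_1})=m.\tag{17}$$

### Step 3: the limit $J\to\infty$

By (7) and (10), and since $\|h_J(t_J)\|_1\to0$, we have $f_J(t_J,y+t_Jv,v)\to f_0(y,v)$ in $L^1$. Pass to a weak-$*$ limit $f$ of the $f_J$.

Locally in $(t,x)$ with $t>0$, the function $\bar f$ is bounded by a multiple of $\langle v\rangle^{-2q}$. Hence $f_J$ and $Df_J$ are locally bounded, uniformly in large $J$.

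The averaging lemma [5] states that if $f_J$ and $Df_J$ are bounded in $L^2_{\rm loc}$, then $\int f_J\varphi(v)\,dv$ is relatively compact in $L^2_{\rm loc}$ for every $\varphi\in C_c^\infty$. Along a subsequence, $f_J(t,x,\cdot)$ therefore converges weakly to $f(t,x,\cdot)$ for almost every $(t,x)$. The tensor products in $(v,v_*)$ then also converge weakly. The domination (10) gives $Q^\pm(f_J,f_J)\rightharpoonup Q^\pm(f,f)$ in $L^1$.

It follows that, for every $t>0$, the functions $f_J(t,y+tv,v)$ converge weakly in $L^1$ to
$$f(t,y+tv,v)=f_0(y,v)+\int_0^tQ(f,f)(t',y+t'v,v)\,dt'.$$
So $f$ is a mild solution with datum $f_0$, and it satisfies (17). **Different values of $m$ give different solutions.**

### Step 4: the stated properties

Property 2 follows from (10), and it implies continuity in $L^1$. We also have $f\le C\delta^{-3}\langle v\rangle^{-\kappa}$, which gives continuity in every $L^p$ with $p<\infty$.

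In cell $n$,
$$\int\langle v\rangle^\gamma g\,dv\le CT_n^{-1}(1-\tau)^3\le C/t.$$
Together with (5), this proves property 4.

Property 2 allows us to integrate (1) against $1$, $v$ and $|v|^2$. The energy flux is locally integrable because $f\le f^\sharp$, and a line spends time at most $2a/|v|$ in a ball of radius $a$. This proves the conservation laws.

The entropy is finite, since $f$ is bounded and $\int\Theta f<\infty$. For the entropy identity, put $f_\lambda=f+\lambda e^{-\Theta}$ with $0<\lambda<1$. The solution is now fixed, and constants may depend on it. We have
$$Df_\lambda=Q(f,f),\qquad|\log f_\lambda|\le C(\Theta+|\log\lambda|).$$

Write $a=ff_*$ and $f_\lambda f_{\lambda*}=a+e$. The chain rule and collision symmetry give
$$\Big[\int f_\lambda\log f_\lambda\Big]_0^t=-\frac14\int_0^t\!\!\int B\,(a'-a)\log\frac{a'+e'}{a+e}.$$
By Lemma 1 and $f\le f^\sharp$,
$$\int_0^t\!\!\int B\,(e+e')(\Theta+\Theta_*+|\log\lambda|)\to0\qquad(\lambda\to0).$$

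Let $\mathsf D(a,a')=(a'-a)\log(a'/a)$, extended lower semicontinuously to $a,a'\ge0$. The last display shows that the entropy change equals $-\frac14\iint B\,\mathsf D(a+e,a'+e')+o(1)$. Since $e\ge\lambda^2e^{-\Theta-\Theta_*}$, it also shows that $\iint B\,\mathsf D(e,e')\to0$.

The function $\mathsf D$ is convex and homogeneous of degree one, hence subadditive. Subadditivity bounds the upper limit, and Fatou's lemma bounds the lower limit, so
$$\iint B\,\mathsf D(a+e,a'+e')\to\iint B\,\mathsf D(a,a').$$
The entropies converge by dominated convergence. This proves property 3.

Finally, apply (2) with $T=V^{-s}$ to the whole family. By (3), the mass, the energy, the radius of the initial spatial support and $\sup\langle v\rangle^\kappa f$ all tend to zero as $V\to\infty$, uniformly in $m$. For large $V$ they are at most $\eta$. ∎
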